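# From Boltzmann to Navier–Stokes in the plane with an arbitrary measure as initial vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the two-dimensional incompressible Navier–Stokes–Fourier system from the Boltzmann equation when the initial vorticity is an arbitrary finite measure. There is no restriction on its size, sign or atoms, and vortex cores may be as thin as a fixed multiple of the mean free path. The convergence is strong and global in time, with the optimal range of rates. In particular, the initial layer instability of the kinetic Lamb–Oseen vortex found by Dolce and Gallagher is transient. The main tool is a linear stability estimate for Navier–Stokes that is uniform over all vorticities of bounded total variation.

## 1. Introduction

### Setting

Let $x\in\mathbb R^2$ and $v\in\mathbb R^d$, with $d=2$ or $3$. We regard $\mathbb R^2$ as a subspace of $\mathbb R^d$. Set $\mu=(2\pi)^{-d/2}e^{-|v|^2/2}$ and
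$$Q(F,G)=\int_{\mathbb R^d\times\mathbb S^{d-1}}|v-v_*|\,\big(F(v_*')G(v')-F(v_*)G(v)\big)\,d\sigma\,dv_*,$$
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Let $\Gamma(f,g)$ be the symmetrization of $\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$, and let $L=2\Gamma(\sqrt\mu,\cdot)$. For $F=\mu+\varepsilon\sqrt\mu f$, the scaled Boltzmann equation is
$$\partial_tf+\varepsilon^{-1}v\cdot\nabla_xf=\varepsilon^{-2}Lf+\varepsilon^{-1}\Gamma(f,f).\tag{1}$$
Solutions are mild, that is, they satisfy (1) integrated along characteristics. The expected limit is
$$\iota(u,\theta):=u\cdot v\sqrt\mu+\theta\,e_\theta,\qquad e_\theta=\tfrac12(|v|^2-d-2)\sqrt\mu,$$
where
$$\partial_tu+\mathbb P\operatorname{div}(u\otimes u)=\kappa_u\Delta u,\qquad \operatorname{div}u=0,\qquad \partial_t\theta+\operatorname{div}(u\theta)=\kappa_\theta\Delta\theta.\tag{2}$$
Here $\mathbb P$ is the Leray projector and $\kappa_u,\kappa_\theta>0$ are determined by $L$.

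Write $\mathrm{BS}[\omega]=\frac{x^\perp}{2\pi|x|^2}*\omega$. The Lamb–Oseen vortex of circulation $\alpha$ is $V^\alpha(t)=e^{\kappa_ut\Delta}\mathrm{BS}[\alpha\delta_0]$. Put $\langle v\rangle=1+|v|$ and $\langle t\rangle=1+t$. Fix $k>1+d/2$ and set
$$\|f\|_q=\operatorname*{ess\,sup}_v\,\langle v\rangle^k\|f(\cdot,v)\|_{L^q_x}.$$
Define $\|f\|_{1,\infty}$ and $\|f\|_{\mathcal M}$ likewise, using weak $L^1$ and total variation in $x$. For functions of $x$ alone, these symbols denote the usual norms.

### Previous results

The Navier–Stokes equation in the plane is globally well posed for every finite measure as initial vorticity. Existence is due to Cottet and to Giga–Miyakawa–Osada. Uniqueness for large atoms is due to Gallay–Wayne [GW] and Gallagher–Gallay [GG].

The known derivations from (1) do not reach this class.

- The weak theory, culminating in Golse–Saint-Raymond [GSR], produces finite energy solutions.
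- In the strong theory begun by Bardos–Ukai [BU], Gallagher–Tristani [GT] prove global convergence for large data in $H^s\cap L^1(\mathbb R^2)$, $s>1$. Gervais–Lods [GL] treat general collision operators. Carrapatoso–Gallagher–Tristani [CGT] reach the critical Sobolev space in dimension three. These results also require finite energy, which in the plane excludes both point vortices and nonzero total circulation.
- In the inviscid regime, Kim–Nguyen [KN] derive point vortex dynamics on finite time intervals, from cores far wider than the mean free path. Bae–Kim [BK] reach nonnegative vorticity measures in $H^{-1}_{\rm loc}$, which have no atoms.

Dolce and Gallagher [DG] asked whether the Lamb–Oseen vortex is a hydrodynamic limit. For $d=2$ they studied the datum
$$f_{\rm in}^\varepsilon=u_{\rm in}^\varepsilon\cdot v\sqrt\mu,\qquad u_{\rm in}^\varepsilon=\frac{\chi(\varepsilon^\gamma|x|)\,x^\perp}{2\pi(|x|^2+K^2\varepsilon^2)},\tag{DG}$$
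where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$, $0<\gamma<1$, and $K$ is large. They proved that the solution departs from the fluid prediction by at least $ct/\varepsilon^3$ for $t\lesssim\varepsilon^2|\log\varepsilon|^{-6}$. They left open the behaviour at later times, and the limit for general measures.

### New results

**Theorem 1.** Let $M\ge1$, $0<a<1$ and $\eta>0$. There is $m=m(M,a,\eta,k,d)>0$ such that the following holds for every $\varepsilon>0$. Let $u_0=\mathrm{BS}[\omega_0]$, $\theta_0\in L^2$ and $f_{\rm in}=\iota(u_0,\theta_0)+g_{\rm in}$, with
$$\|\omega_0\|_{\mathcal M}+\|\nabla\theta_0\|_{\mathcal M}+\varepsilon^{-1}\|g_{\rm in}\|_{1,\infty}\le M,\tag{3}$$
$$\varepsilon\big(\|u_0\|_\infty+\|\theta_0\|_\infty+\|g_{\rm in}\|_\infty\big)\le m.\tag{4}$$
Let $(u,\theta)$ solve (2) with data $(u_0,\theta_0)$.

(i) Equation (1) has a global solution with datum $f_{\rm in}$, and
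$$\|f^\varepsilon(t)-\iota(u,\theta)(t)\|_q\le\eta\,\varepsilon^a\,(t+\varepsilon^2)^{\frac1q-\frac{1+a}2},\qquad t\ge0,\quad 2\le q\le\infty.\tag{5}$$
It is the unique solution with $\varepsilon\sup_t\|f^\varepsilon\|_\infty\le c_0$, where $c_0=c_0(k,d)>0$.

(ii) (Ill-prepared data.) Suppose $a<1/2$. Add to the datum any $h_{\rm in}$ such that
$$\|h_{\rm in}\|_2+\|\nabla_xh_{\rm in}\|_{\mathcal M}\le M,\qquad\varepsilon\|h_{\rm in}\|_\infty\le m,\qquad\int h_{\rm in}e_\theta\,dv=0,$$
and $\int h_{\rm in}v\sqrt\mu\,dv$ is a gradient. Then (i) still holds with $q=\infty$.

(iii) Statement (i) is false for $a=1$, however large $\eta$ is.

The bound (3) is arbitrary, and (4) says only that the Mach number is small. No continuity is assumed, so vortex sheets with bounded velocity need no regularization. The term $g_{\rm in}$ allows the positive data $F_{\rm in}=\mu(v-\varepsilon u_0(x))$. For these, $|g_{\rm in}|\le C\varepsilon|u_0|^2\mu^{1/4}$, and $\|u_0\|_{L^{2,\infty}}\le C\|\omega_0\|_{\mathcal M}$.

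**Corollary 2 (every measure is reached).** Let $\|\omega_0\|_{\mathcal M}\le M$, let $u$ be the Navier–Stokes solution with initial vorticity $\omega_0$, and let $0<a<1$. There are $K_0,C$, depending only on $M,a,k,d$, with the following property. If $\ell\ge K_0\varepsilon$, the solution with datum $F_{\rm in}=\mu\big(v-\varepsilon e^{\ell^2\Delta}\mathrm{BS}[\omega_0]\big)$ is global, and
$$\|f^\varepsilon(t)-u(t)\cdot v\sqrt\mu\|_q\le C\ell^a\,t^{\frac1q-\frac{1+a}2},\qquad t\ge\ell^2,\quad2\le q\le\infty.$$

**Corollary 3 (the instability is transient).** Let $0<a<1$. For all sufficiently large $K$, independently of $\varepsilon$, the solution with datum (DG) is global, and
$$\|f^\varepsilon(t)-V^1(t)\cdot v\sqrt\mu\|_\infty\le C_K\,\varepsilon^at^{-\frac{1+a}2}+C\varepsilon^\gamma,\qquad t\ge\varepsilon^2.$$
Moreover, as $\varepsilon\to0$, the function $\varepsilon f^\varepsilon(\varepsilon^2\tau,\varepsilon y,v)$ converges in $\|\cdot\|_\infty$, uniformly in $\tau\ge0$, to a global solution $f_*$ of (1) with $\varepsilon=1$. This transition profile satisfies $\|f_*(\tau)-V^1(\tau)\cdot v\sqrt\mu\|_\infty=O(\tau^{-(1+a)/2})$ as $\tau\to\infty$.

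**Corollary 4 (kinetic Gallay–Wayne theorem).** In Theorem 1, fix $\varepsilon$ and put $\alpha=\omega_0(\mathbb R^2)$. Then $\sqrt t\,\|f^\varepsilon(t)-V^\alpha(t)\cdot v\sqrt\mu\|_\infty\to0$ as $t\to\infty$.

These results rest on the following theorem about the fluid equation. Let $\Phi_u(t,s)$ be the propagator of the linearized equation
$$\partial_tw+\mathbb P\operatorname{div}(u\otimes w+w\otimes u)=\kappa_u\Delta w.$$

**Theorem 5.** Let $M,\delta>0$ and $1<p<2$. There is $C$ such that every Navier–Stokes solution with $\|\omega_0\|_{\mathcal M}\le M$ satisfies
$$\|\Phi_u(t,s)\|_{L^p\to L^p}\le C(t/s)^\delta,\qquad0<s\le t<\infty.$$

Gronwall's lemma gives only $(t/s)^{C(M)}$, which is useless for errors created at $s=\varepsilon^2$. The estimates of [GG] depend on the particular measure, for instance through the distances between its large atoms.

**Scope.** The constant $m$ comes from a compactness argument and is not explicit. We do not treat the unbounded datum $\mathrm{BS}[\delta_0]\cdot v\sqrt\mu$ itself. No nonnegative density has its moments: by Cauchy–Schwarz, if $F\ge0$ has the mass, momentum and energy of $\mu(1+\varepsilon u_0\cdot v)$, then $\varepsilon|u_0|\le\sqrt d$.

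**Method.** At all but boundedly many scales, a finite measure looks near every point like a single point vortex, and point vortices are stable. This gives Theorem 5. Counting exceptional scales in this way is an idea from quantitative stratification [CN]. We then perturb around the fluid solution, as in [BU, GT]. Sound waves are controlled by dispersion, following Ukai [U]. Pointwise bounds come from the double Duhamel argument of Vidav and Guo [Guo].

## 2. Uniform linear stability

In this section we rescale so that $\kappa_u=1$. We use two known results.

First, by [GG, Theorems 1.1 and 1.2], each finite measure $\omega_0$ generates a unique solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ of the vorticity equation that is bounded in $L^1$ and satisfies $\omega(t)\rightharpoonup\omega_0$ as $t\to0$. It obeys $\|\omega(t)\|_1\le\|\omega_0\|_{\mathcal M}$. With $\alpha=\omega_0(\mathbb R^2)$, it also obeys $t^{1-1/q}\|\omega(t)-\operatorname{curl}V^\alpha(t)\|_q\to0$ as $t\to\infty$, for $1\le q\le\infty$.

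Suppose $\|\omega_0\|_{\mathcal M}\le M$. Nash's estimate, the inequality $\|\mathrm{BS}[\omega]\|_\infty^2\le C\|\omega\|_1\|\omega\|_\infty$, and parabolic regularity on $[t/2,t]$ give
$$\|u(t)\|_{L^{2,\infty}}+\sqrt t\,\|u(t)\|_\infty\le CM,\qquad\|\nabla^j\omega(t)\|_q\le C_{j,M}\,t^{\frac1q-1-\frac j2}\quad(1\le q\le\infty).\tag{6}$$

Second, let $\zeta$ solve the vorticity equation linearized at $V^\alpha$, with $\zeta(1)\in C_c^\infty$ of mean zero. For every $\alpha\in\mathbb R$, by [GW] (see [GM, Proposition 2.4]),
$$\big\|(1+|y|)^3\,t\,\zeta(t,\sqrt t\,y)\big\|_{L^2_y}\le Ct^{-1/2},\qquad t\ge1.$$
For mean-zero functions and $1<p<2$, one has $\|\mathrm{BS}[\zeta]\|_p\le C\|(1+|y|)^3\zeta\|_2$, by [GG, Proposition 2.3(iii)] and Hölder's inequality. Hence
$$\|\Phi_{V^\alpha}(t,1)\nabla^\perp\psi\|_p\le C_{\alpha,\psi}\,t^{\frac1p-1}\qquad\text{for }\psi\in C_c^\infty,\ t\ge1.\tag{7}$$

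**Lemma 6.** If $\|\omega_0^n\|_{\mathcal M}\le M$ and $\omega_0^n\rightharpoonup\omega_0$ weak-$*$, then $u^n\to u$ locally uniformly on $(0,\infty)\times\mathbb R^2$.

*Proof.* By (6) and the equation, every subsequence of $\omega^n$ has a further subsequence converging locally uniformly. The Biot–Savart kernel is locally integrable and vanishes at infinity, so the velocities converge locally uniformly too. The limit solves the vorticity equation and satisfies (6). For $\varphi\in C_c^\infty$,
$$\Big|\int\varphi\,\omega^n(t)\,dx-\int\varphi\,d\omega_0^n\Big|\le C_{\varphi,M}(t+\sqrt t).$$
So the limit has initial trace $\omega_0$, and uniqueness identifies it. ∎

### Proof of Theorem 5

**Step 1: localization.** Define $w(t)=\Phi_u(t,s)w_0$ for every $w_0\in L^p$, divergence free or not, by
$$w(t)=e^{(t-s)\Delta}w_0-\int_s^te^{(t-\tau)\Delta}\mathbb P\operatorname{div}(u\otimes w+w\otimes u)\,d\tau.\tag{8}$$
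The kernel of $e^{t\Delta}\mathbb P\operatorname{div}$ is bounded by $C(\sqrt t+|x|)^{-3}$, which has $L^1$ norm $Ct^{-1/2}$. Insert this bound and (6) in the Picard series. We obtain kernels $\Lambda_t\ge0$, depending only on $M$, such that
$$|\Phi_u(t,1)w_0|\le\Lambda_t*|w_0|,\qquad\sup_{1<t\le T}\|\Lambda_t\|_1<\infty\quad\text{for each }T.$$

Given $T$, choose $R$ with $\|\Lambda_T\|_{L^1(|x|\ge R)}\le1$. Tile the plane by squares $\Omega$ of side $R$, and let $\Omega^*$ be the concentric square of side $3R$. On $\Omega$, the contribution of $w_0\mathbf 1_{\mathbb R^2\setminus\Omega^*}$ is at most $(\Lambda_T\mathbf 1_{|x|\ge R})*|w_0|$. The squares $\Omega^*$ overlap nine times, so
$$\|\Phi_u(T,1)\|\le1+9\sup_\Omega\|\Phi_u(T,1)\mathbf 1_{\Omega^*}\|.\tag{9}$$

We also need a continuity property. If $u^n,u$ satisfy (6) and $u^n\to u$ locally uniformly, then
$$\big\|\big(\Phi_{u^n}(T,1)-\Phi_u(T,1)\big)\mathbf 1_{\Omega^*}\big\|\to0.\tag{10}$$
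To see this, let $w=\Phi_u(\tau,1)\mathbf 1_{\Omega^*}w_0$ with $\|w_0\|_p\le1$. For every $r$,
$$\big\||u^n-u|\,|w(\tau)|\big\|_p\le\|\Lambda_\tau\|_1\sup_{\Omega^*+B(0,r)}|u^n-u|(\tau)+CM\|\Lambda_\tau\|_{L^1(|x|\ge r)}.$$
The left side is therefore bounded, and tends to zero for each $\tau$, uniformly in $w_0$. Subtracting the two equations (8) and applying the singular Gronwall lemma proves (10).

**Step 2: one vortex.** Let $Dw=2^{2/p}w(2\,\cdot)$, an isometry of $L^p$, and put $J_\alpha=D\,\Phi_{V^\alpha}(4,1)$. Self-similarity gives $J_\alpha^n=D^n\Phi_{V^\alpha}(4^n,1)$.

We have $\|J_0\|\le1$. The operator $J_\alpha-J_0$ is compact by (8) and the Kolmogorov–Riesz criterion, because $V^\alpha$ vanishes at infinity. So the spectrum of $J_\alpha$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Suppose $\lambda$ is such an eigenvalue. The space $L^p_\sigma$ of divergence-free fields is invariant and contains the range of $J_\alpha-J_0$. Thus $J_\alpha$ induces a contraction on $L^p/L^p_\sigma$, and the eigenvectors for $\lambda$ lie in $L^p_\sigma$. Since $|\lambda|>1$, the Riesz projection at $\lambda$ annihilates every vector with bounded orbit. By (7) it annihilates $\nabla^\perp C_c^\infty$, which is dense in $L^p_\sigma$. This is a contradiction, so $J_\alpha$ has spectral radius at most $1$.

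For each $\alpha$ there is therefore $n$ with $\|J_\alpha^n\|<2^{n\delta}$. This inequality persists for nearby $\alpha$, since $J_\alpha$ is norm continuous. Compactness of $[-M,M]$ and submultiplicativity give $\|J_\alpha^n\|\le C2^{n\delta}$ for all $n$ and all $|\alpha|\le M$. We can now fix $T=4^n$ so large that
$$2+9\sup_{|\alpha|\le M}\|\Phi_{V^\alpha}(T,1)\|\le T^\delta.\tag{11}$$

**Step 3: good scales.** Let $\varpi$ be the image of $|\omega_0|\otimes|\omega_0|$ under $(x,y)\mapsto|x-y|$. We claim that there is $N$, independent of $\omega_0$, such that
$$\varpi([1/N,N])\le1/N\quad\Longrightarrow\quad\|\Phi_u(T,1)\|\le T^\delta.\tag{12}$$

Otherwise, take a counterexample $\omega_0^n$ for each $N=n$. By (9), after translating each one, there is a fixed square $\Omega^*$ with
$$9\|\Phi_{u^n}(T,1)\mathbf 1_{\Omega^*}\|>T^\delta-1.$$
Pass to a subsequence with $\omega_0^n\rightharpoonup\omega_0$ and $|\omega_0^n|\rightharpoonup\varrho$. Every compact set disjoint from the diagonal eventually lies in $\{1/n\le|x-y|\le n\}$. Hence $\varrho\otimes\varrho$ vanishes off the diagonal, and $\varrho$ is supported on at most one point.

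It follows that $\omega_0=\alpha\delta_{x_0}$ with $|\alpha|\le M$. Lemma 6 and (10) now give $9\|\Phi_{V^\alpha}(T,1)\|\ge T^\delta-1$, contradicting (11).

**Step 4: counting bad scales.** Put $r_j^2=T^js$. Call $j$ bad if $\varpi([r_j/N,Nr_j])>1/N$. These intervals overlap at most $1+4\log N/\log T$ times, and $\varpi$ has mass at most $M^2$. So the number of bad indices is at most
$$NM^2(1+4\log N/\log T).$$
By scaling and (12), $\|\Phi_u(T^{j+1}s,T^js)\|\le T^\delta$ for every other $j$. The bad intervals, and the last incomplete one, each contribute a bounded factor by Step 1. Multiplying these bounds proves the theorem. ∎

## 3. Linear kinetic estimates

The substitution $f^\varepsilon(t,x,v)=\varepsilon^{-1}f(t/\varepsilon^2,x/\varepsilon,v)$ reduces Theorem 1 to $\varepsilon=1$. We assume $\varepsilon=1$ in Sections 3–5.

Let $H=L^2(\langle v\rangle^2dv)$. We use the auxiliary norms
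$$|h|_2=\|h\|_{L^2_{x,v}},\qquad|h|_\infty=\sup_{x_0}\|h\|_{L^2(B(x_0,1)\times\mathbb R^d)}.$$
Since $k>1+d/2$, we have $\|h\|_{L^2_xH}\le C\|h\|_2$. Splitting frequencies gives
$$|h|_\infty\le C\|\hat h\|_{L^1(|\xi|\le1;L^2_v)}+C\|\hat h\|_{L^2(|\xi|\ge1;L^2_v)}.\tag{13}$$

Write $L=-\nu(v)+\mathcal K$, where $\nu$ is comparable to $\langle v\rangle$. Recall that $\Gamma(f,g)\perp\ker L$. If $1/r=1/q_1+1/q_2$, then
$$\|\nu^{-1}\Gamma(f,g)\|_r\le C\|f\|_{q_1}\|g\|_{q_2},\qquad\|\Gamma(f,g)\|_{L^2_v}\le C\|f\|_H\|g\|_H.\tag{14}$$
The first bound follows from the Minkowski and Hölder inequalities and $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$. The second follows from Cauchy–Schwarz and the pre-post collisional change of variables.

### 3.1 Recovering weighted norms

**Lemma 7.** Let $q\in\{2,\infty\}$ and $\lambda\ge0$. The solution $h=U(t)h(0)+\mathcal DS$ of $\partial_th+v\cdot\nabla h=Lh+S$ satisfies
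$$\sup_{t\le T}\|h\|_q\le C_T\Big(\|h(0)\|_q+\sup_{t\le T}\|\nu^{-1}S\|_q\Big),\tag{15}$$
$$\sup_{t\le T}\langle t\rangle^\lambda\|h\|_q\le C_\lambda\Big(\|h(0)\|_q+\sup_{t\le T}\langle t\rangle^\lambda\big(\|\nu^{-1}S\|_q+|h|_q\big)\Big).\tag{16}$$
Here $U$ is the linearized semigroup, $\mathcal DS(t)=\int_0^tU(t-s)S(s)\,ds$, and $C_\lambda$ is independent of $T$.

*Proof.* By Carleman's representation, the gain part of $\mathcal K$ has kernel
$$\frac{c_d}{|z|}\int_{y\perp z}|y+z|^{3-d}\sqrt{\mu(v+y)\mu(v+y+z)}\,dy$$
at $(v,v+z)$. The loss part is a multiple of $|z|\sqrt{\mu(v)\mu(v+z)}$. Both are bounded by
$$C\langle v\rangle^{3-d}|z|^{-1}\exp\big(-c|z|^2-c(v\cdot z)^2/|z|^2\big).$$
Integration over the direction of $z$ gains a factor $\langle v\rangle^{-1}$. Thus $\mathcal K$ is bounded for $\|\cdot\|_q$, and also on $L^2_v$ by Schur's test.

Let $\mathcal K_R$ have the kernel restricted to $|v|\le R$ and $1/R\le|z|\le R$. These operators are uniformly bounded for $\|\cdot\|_q$. The norm $\delta_R$ of $\nu^{-1}(\mathcal K-\mathcal K_R)$ tends to zero as $R\to\infty$.

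Set $\mathcal GS=\int_0^te^{-\nu\tau}S(t-\tau,x-\tau v,v)\,d\tau$, and let $N(h)$ be the left side of (16). Then $N(\mathcal GS)\le C_\lambda N(\nu^{-1}S)$. Existence and (15) follow by iterating in $\mathcal K$. Next,
$$h=h_1+\mathcal G\mathcal K_Rh,\qquad N(h_1)\le C_\lambda\big(\|h(0)\|_q+N(\nu^{-1}S)+\delta_RN(h)\big).$$
For $q=2$, use $\|\mathcal K_Rh\|_2\le C_R|h|_2$ and take $R$ large.

For $q=\infty$, iterate once more to get $h=h_1+\mathcal G\mathcal K_Rh_1+\mathcal G\mathcal K_R\mathcal G\mathcal K_Rh$. We have
$$\langle v\rangle^k|\mathcal K_R\mathcal G\mathcal K_Rh|\le C_R\int_0^te^{-c\tau}\int_{|v'|,|v''|\le2R}|h(t-\tau,x-\tau v',v'')|\,dv'\,dv''\,d\tau.$$
The range $\tau\le\tau_0$ contributes at most $C_R\tau_0\langle t\rangle^{-\lambda}N(h)$. For $\tau\ge\tau_0$, substitute $y=x-\tau(v_1',v_2')$. The inner integral is then at most $C_{R,\tau_0}|h(t-\tau)|_\infty$. Choose $R$ large, then $\tau_0$ small, and absorb the terms containing $N(h)$. ∎

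### 3.2 Spectral decomposition

For $\xi\ne0$, $\ker L$ is the orthogonal sum of $\{w\cdot v\sqrt\mu:w\perp\xi\}$, the line spanned by $e_\theta$, and the two lines spanned by
$$\Big(\frac{|v|^2}{\sqrt{d(d+2)}}\mp\frac{v\cdot\xi}{|\xi|}\Big)\sqrt\mu.$$
Call the orthogonal projections $P_u,P_\theta,P_\pm$. Put $z_j=ic_j|\xi|-\kappa_j|\xi|^2$, where $c_u=c_\theta=0$ and $c_\pm=\pm\sqrt{1+2/d}$.

We use the Ellis–Pinsky theorem for $B(\xi)=L-iv\cdot\xi$ on $L^2_v$ ([EP]; see [BU] and the appendix of [GT]). There are positive constants $\kappa_j,\xi_0,c$ with the following properties.

- For $|\xi|\ge\xi_0$, $\|e^{tB(\xi)}\|\le Ce^{-ct}$.
- For $0<|\xi|\le\xi_0$, there are mutually annihilating eigenprojections $\Pi_j=P_j+O(|\xi|)$, with eigenvalues $\lambda_j=z_j+O(|\xi|^3)$, such that $e^{tB(\xi)}=\sum_je^{t\lambda_j}\Pi_j+O(e^{-ct})$.

Let $E(t)$ and $W(t)$ be the Fourier multipliers with symbols $e^{tz_u}P_u+e^{tz_\theta}P_\theta$ and $\sum_\pm e^{tz_\pm}P_\pm$. They describe the incompressible modes and the sound waves. Put $Z=E+W$ and $[\xi]=\min(1,|\xi|)$.

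**Lemma 8.** We have
$$\|e^{tB(\xi)}\|\le Ce^{-c[\xi]^2t},\qquad\|e^{tB(\xi)}-\hat Z(t,\xi)\|\le C[\xi]e^{-c[\xi]^2t}+Ce^{-ct}.\tag{17}$$
On $\ker L$ the last term can be omitted. On $(\ker L)^\perp$,
$$U(t)=Z(t)\,v\cdot\nabla L^{-1}+\mathcal R(t),\qquad[\xi]^j\|\hat{\mathcal R}(t,\xi)\|\le Ct^{-\frac12}\langle t\rangle^{-\frac{1+j}2}\quad(j=0,1).\tag{18}$$

*Proof.* For $|\xi|\ge\xi_0$, estimate each term separately. For $|\xi|\le\xi_0$, after decreasing $\xi_0$ if necessary,
$$|e^{t\lambda_j}-e^{tz_j}|\le C|\xi|e^{-c|\xi|^2t}.$$
This gives (17). If $h\in\ker L$, write $h=\sum_j\Pi_jh+O(|\xi|)\|h\|$ and apply the first bound of (17) to the error. This removes the last term.

If $h\perp\ker L$, then $h=B(\xi)L^{-1}h+iv\cdot\xi L^{-1}h$. Here $\nu L^{-1}=\mathcal KL^{-1}-I$ is bounded, and $P_jL^{-1}h=0$. Therefore
$$\Pi_jh=\lambda_j\Pi_jL^{-1}h+\Pi_j(iv\cdot\xi)L^{-1}h=P_j(iv\cdot\xi)L^{-1}h+O(|\xi|^2)\|h\|.$$
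So $\|\hat{\mathcal R}\|\le C|\xi|[\xi]e^{-c|\xi|^2t}+Ce^{-ct}$ for all $\xi$, which implies (18). ∎

From (13) and (17),
$$|(U-Z)(t)h|_2\le C\langle t\rangle^{-1/2}|h|_2,\qquad|(U-Z)(t)h|_\infty\le C\langle t\rangle^{-1}|h|_2.\tag{19}$$

We also need dispersion. Let $\Theta(\xi)$ be smooth away from $0$ and homogeneous of degree $n\ge-1$. The inverse Fourier transform of $\Theta e^{-\kappa_\pm|\xi|^2}$ lies in $\dot B^{3/2}_{1,1}(\mathbb R^2)$. The classical wave estimate
$$\|e^{i\tau|\nabla|}\phi\|_\infty\le C|\tau|^{-1/2}\|\phi\|_{\dot B^{3/2}_{1,1}}$$
and scaling show that the kernel of $\Theta e^{tz_\pm}$ is bounded by $Ct^{-5/4-n/2}$.

Take $n=1$ and interpolate with the $L^2$ bound $Ct^{-1/2}$. Then take $n=-1$, using $\hat h=-i|\xi|^{-2}\xi\cdot\widehat{\nabla h}$. Since $\ker L$ is finite dimensional, we obtain
$$\|W(t)\,v\cdot\nabla L^{-1}S\|_3\le Ct^{-11/12}\|S\|_{L^{3/2}_xL^2_v},\qquad\|W(t)h\|_\infty\le Ct^{-3/4}\|\nabla h\|_{\mathcal M}\quad(h\in L^2).\tag{20}$$

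Finally, we identify the nonlinearity. For $\phi\in\ker L$, expanding $Q(F,F)=0$ to second order along Maxwellians gives $\Gamma(\phi,\phi)=-\frac12L(\phi^2/\sqrt\mu)$, as in [BGL]. If $\phi=\iota(u,\theta)$ and $w\perp\xi$, then
$$\tfrac12\int(v\cdot\xi)(v\cdot w)\,\phi^2\,dv=(u\cdot\xi)(u\cdot w),\qquad\tfrac12\int v\,e_\theta\,\frac{\phi^2}{\sqrt\mu}\,dv=\|e_\theta\|_{L^2_v}^2\,u\theta.$$
The functions $(v\cdot\xi)(v\cdot w)\sqrt\mu$ and $ve_\theta$ are orthogonal to $\ker L$. Hence
$$E(t)\,v\cdot\nabla L^{-1}\Gamma(\phi,\phi)=-\iota\Big(e^{\kappa_ut\Delta}\mathbb P\operatorname{div}(u\otimes u),\ e^{\kappa_\theta t\Delta}\operatorname{div}(u\theta)\Big).\tag{21}$$

## 4. Estimates on the fluid solution

Assume (3) and (4) with $\varepsilon=1$ and $m\le1$. Fix exponents
$$\frac a2<b<\beta<\frac12,\qquad\frac1p=\frac12+\beta.$$
From now on, constants may depend on $M,k,d$ and the exponents, but not on $m$ or the data. The symbol $o(1)$ denotes a quantity tending to zero as $m\to0$, uniformly in the data. We repeatedly use
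$$\int_0^t(t-s)^{-\sigma_1}\langle s\rangle^{-\sigma_2}\,ds\le C\langle t\rangle^{1-\sigma_1-\sigma_2},\qquad0\le\sigma_1,\sigma_2<1.$$

**Lemma 9.** The pair $\mathbf u=(u,\theta)$ satisfies
$$\|\mathbf u(t)\|_q\le C_q\min\big(m,\langle t\rangle^{-1/2}\big)^{1-2/q}\qquad(2<q\le\infty),\tag{22}$$
$$\|\nabla\mathbf u(t)\|_q+\sqrt t\,\|\partial_t\mathbf u(t)\|_q\le Ct^{\frac1q-1}\qquad(t\ge1,\ q=2,\infty),\tag{23}$$
$$|\xi|\,|\hat{\mathbf u}_0(\xi)|\le C,\qquad\big\|[\xi]\hat{\mathbf u}_0\big\|_2=o(1).\tag{24}$$

*Proof.* The mild formulation gives
$$\|u(t)\|_\infty\le m+C\int_0^t(t-s)^{-1/2}\|u(s)\|_\infty^2\,ds.$$
For mollified data, a continuity argument yields $\|u(t)\|_\infty\le2m$ for $t\le c/m^2$. Lemma 6 removes the mollification. Together with (6) and interpolation, this proves (22) for $u$.

The maximum principle gives $\|\theta\|_\infty\le m$. The energy and Sobolev inequalities give $\|\theta(t)\|_2\le\|\theta_0\|_2\le CM$. By (6) and parabolic regularity on $[t/2,t]$, we have $\|\nabla^j\mathbf u\|_2\le C_jt^{-j/2}$ for all $j\ge1$. The Gagliardo–Nirenberg inequality and (2) then give (22) for $\theta$, and (23).

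The first bound in (24) follows from (3). Since $\Delta\mathbf u_0$ is a first derivative of a finite measure, $\|(1-e^{s\Delta})\mathbf u_0\|_1\le C\sqrt s$. The same function is bounded by $2m$. Taking $s=\rho^{-2}$ gives $\int_{|\xi|\ge\rho}|\hat{\mathbf u}_0|^2\le Cm/\rho$. Thus $\|[\xi]\hat{\mathbf u}_0\|_2^2\le C(\rho^2+m/\rho)$, and we choose $\rho=m^{1/3}$. ∎

**Lemma 10.** Let $(w,\vartheta)$ have zero initial data and solve
$$\partial_tw+\mathbb P\operatorname{div}(u\otimes w+w\otimes u)=\kappa_u\Delta w+\mathbb P\operatorname{div}\Sigma,$$
$$\partial_t\vartheta+\operatorname{div}(u\vartheta+w\theta)=\kappa_\theta\Delta\vartheta+\operatorname{div}\Sigma'.$$
If $\|(\Sigma,\Sigma')(t)\|_2\le\langle t\rangle^{-b-1/2}$, then $\|(w,\vartheta)(t)\|_2\le C\langle t\rangle^{-b}$.

*Proof.* Consider first the two planar components of $w$. Put
$$w_1=\int_0^te^{\kappa_u(t-s)\Delta}\mathbb P\operatorname{div}\Sigma\,ds,$$
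so that $\|w_1\|_2\le C\langle t\rangle^{-b}$. The difference $w_2=w-w_1$ solves the same equation with $\Sigma$ replaced by $\Sigma_1=-(u\otimes w_1+w_1\otimes u)$. By (22),
$$\|\Sigma_1(t)\|_p\le C\|u\|_{1/\beta}\|w_1\|_2\le C\langle t\rangle^{\beta-b-1/2}.$$

Let $I_0=[0,1]$ and $I_j=[2^{j-1},2^j]$ for $j\ge1$. Let $y_j$ be the solution with zero data and forcing $\Sigma_1\mathbf 1_{I_j}$. On $I_j$ we have $\|u\|_\infty\le C2^{-j/2}$, so the singular Gronwall lemma gives $\|y_j\|_p\le C2^{j(\beta-b)}$ there. At later times Theorem 5 gives
$$\|y_j(t)\|_p\le C(t/2^j)^\delta\,2^{j(\beta-b)}.$$
Choose $\delta<\beta-b$ and sum over the intervals meeting $[0,t]$. This gives $\|w_2(t)\|_p\le C\langle t\rangle^{\beta-b}$. Duhamel's formula for the heat equation now yields
$$\|w_2(t)\|_2\le C\int_0^t(t-s)^{-1/p}\big(\|\Sigma_1\|_p+\|u\|_\infty\|w_2\|_p\big)\,ds\le C\langle t\rangle^{-b}.$$

For $\vartheta$, move $w\theta$ into the forcing, since $\|w\theta\|_2\le C\langle t\rangle^{-b-1/2}$. Then repeat the argument, using that the advection-diffusion propagator is an $L^p$ contraction. When $d=3$, the third component of $w$ solves an advection-diffusion equation and is treated in the same way. ∎

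## 5. Proof of Theorem 1

Put $\bar f=\iota(u,\theta)$ and $f=\bar f+g$. Equation (1) becomes
$$g=g^0+\mathcal Tg+\mathcal D\Gamma(g,g),\tag{25}$$
where
$$\mathcal Tg=2\mathcal D\Gamma(\bar f,g),\qquad g^0=U(t)f_{\rm in}+\mathcal D\Gamma(\bar f,\bar f)-\bar f.$$
We use the norms
$$\|g\|_X=\sup_t\Big(\langle t\rangle^b\|g\|_2+\langle t\rangle^{\frac{1+a}2}\|g\|_\infty\Big),\qquad\|S\|_Y=\sup_t\,\langle t\rangle^{b+\frac12}|S|_2.$$

If $S\perp\ker L$, then $ZS=0$, and (19) gives
$$|\mathcal DS|_2\le C\langle t\rangle^{-b}\|S\|_Y,\qquad|\mathcal DS|_\infty\le C\langle t\rangle^{-b-\frac12}\log(2+t)\,\|S\|_Y.$$
Since $b>a/2$, (16) yields
$$\|\mathcal DS\|_X\le C\big(\|S\|_Y+\|\nu^{-1}S\|_X\big).\tag{26}$$
In particular, by (14),
$$\|\mathcal D\Gamma(g_1,g_2)\|_X\le C\|g_1\|_X\|g_2\|_X.\tag{27}$$

### 5.1 The linearized operator

The operator $\mathcal T$ is bounded on $X$, but it need not be small.

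**Proposition 11.** For small $m$, the operator $I-\mathcal T$ is invertible on $X$, and its inverse is bounded uniformly in the data.

*Proof.* By (14) and (15), the equation $g=h+\mathcal Tg$ can be solved uniquely on successive unit time intervals, with contraction constant $Cm$. It suffices to bound $\|g\|_X$ on $[0,T]$, uniformly in $T$. All norms below are taken on that interval.

Introduce the seminorm $\mathcal N(g)=\|\Gamma(\bar f,g)\|_Y$. By (14), (22) and (26),
$$\mathcal N(g)\le C\sup_t\langle t\rangle^b\|g\|_{L^2_xH}\le C\|g\|_X,\qquad\|\mathcal Tg\|_X\le C\mathcal N(g)+Cm\|g\|_X.\tag{28}$$
Use (18) to split $\mathcal T=\mathcal T_E+\mathcal T_W+\mathcal T_{\mathcal R}$. The first two parts take values in $\ker L$.

*Sound waves.* By (14), (20) and (22),
$$\|\mathcal T_Wg(t)\|_3\le C\|g\|_X\int_0^t(t-s)^{-\frac{11}{12}}\langle s\rangle^{-\frac13-b}\,ds\le C\langle t\rangle^{-b-\frac14}\|g\|_X.$$
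Also $\|\bar f\|_6\le Cm^{1/6}\langle t\rangle^{-1/4}$. Hence $\mathcal N(\mathcal T_Wg)\le Cm^{1/6}\|g\|_X$.

*The remainder.* Use $\|\hat{\mathcal R}(t)\|\le Ct^{-3/4}$ and $\|\bar f\|_\infty\le Cm^{1/2}\langle t\rangle^{-1/4}$. They give
$$|\mathcal T_{\mathcal R}g(t)|_2\le Cm^{1/2}\langle t\rangle^{-b}\|g\|_X.$$
The operators $E(t)v\cdot\nabla L^{-1}$ and $W(t)v\cdot\nabla L^{-1}$ have $L^2$ norm at most $Ct^{-1/2}$. So $\mathcal T_Eg$ and $\mathcal T_Wg$ have $\|\cdot\|_2$ norm at most $C\langle t\rangle^{-b}\|g\|_X$. By (28), the same holds for $\mathcal Tg$, and therefore for $\mathcal T_{\mathcal R}g$. Splitting velocities at $|v|=R$ gives the general inequality
$$\|\phi\|_{L^2_xH}\le CR\,|\phi|_2+CR^{1+\frac d2-k}\|\phi\|_2.$$
Take $R=m^{-1/4}$. Then $\mathcal N(\mathcal T_{\mathcal R}g)\le o(1)\|g\|_X$.

*The incompressible part.* Write $g=G+e$, where
$$G=\mathcal T_Eg,\qquad e=h+\mathcal T_Wg+\mathcal T_{\mathcal R}g.$$
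Then $G=\iota(w,\vartheta)$ with $\operatorname{div}w=0$, and $G=\mathcal T_EG+\mathcal T_Ee$. By the polarized form of (21), this is the system of Lemma 10. Its forcing terms $\Sigma,\Sigma'$ are velocity moments of $2L^{-1}\Gamma(\bar f,e)$. Thus $\mathcal N(G)\le C\mathcal N(e)$, and
$$\mathcal N(g)\le C\mathcal N(e)\le C\|h\|_X+o(1)\|g\|_X.$$
By (28), $\|g\|_X\le C\|h\|_X+o(1)\|g\|_X$. The last term is absorbed when $m$ is small. ∎

### 5.2 The source term

**Proposition 12.** $\|g^0\|_X=o(1)$.

*Proof.* Put $S=\Gamma(\bar f,\bar f)$. By (3), (4) and interpolation, $\|g_{\rm in}\|_q=o(1)$ for every $q>1$.

**Step 1: bounded times.** We show that, for each fixed $T$,
$$\sup_{t\le T}\big(\|g^0\|_2+\|g^0\|_\infty\big)=o(1).\tag{29}$$
The bound in $\|\cdot\|_\infty$ follows from (15) and (22). For $\|\cdot\|_2$, write
$$g^0=U(t)g_{\rm in}+\mathcal DS+(U(t)-I)\bar f(0)-\big(\bar f(t)-\bar f(0)\big).$$
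The first two terms are $o(1)$ by (15), since $\|\mathbf u\|_4^2\le Cm$.

For the third term, let $\phi=e^\Delta\bar f(0)$. By (24), $\|\nabla\phi\|_2+\|\bar f(0)-\phi\|_2=o(1)$. Also $(U(t)-I)\phi=-\mathcal D(v\cdot\nabla\phi)$. So (15) applies again.

By the mild form of (2), the last term is at most $C_T(\|[\xi]\hat{\mathbf u}_0\|_2+m)$. This proves (29).

**Step 2: decay.** We claim that
$$\big\|[\xi]^j\hat g^0(t)\big\|_{L^2_{\xi,v}}\le Ct^{-\beta-j/2},\qquad t\ge2,\quad j=0,1.\tag{30}$$
By (21), the mild form of (2) is
$$\bar f(t)=E(t)\bar f(0)+\int_0^tE(t-s)\,v\cdot\nabla L^{-1}S\,ds.$$
Moreover $W(t)\bar f(0)=0$. So (18) gives
$$g^0=U(t)g_{\rm in}+(U-Z)(t)\bar f(0)+\int_0^t\mathcal R(t-s)S\,ds+\int_0^tW(t-s)\,v\cdot\nabla L^{-1}S\,ds.$$
The Fourier representation applies to $\bar f(0)$, whose transform lies in $L^1+L^2$ by (24).

The Hausdorff–Young and Hölder inequalities give
$$\big\||\xi|^je^{-c|\xi|^2t}\hat h\big\|_{L^2_{\xi,v}}\le Ct^{-\beta-j/2}\|h\|_p.\tag{31}$$
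The function $S$ is a finite sum of fixed rapidly decaying functions of $v$, with coefficients quadratic in $\mathbf u$. By Lemma 9, $\|S\|_2\le C\langle s\rangle^{-1/2}$ for all $s$. For $s\ge1$ and $r\in\{p,2\}$,
$$\|S\|_r+s\|\partial_sS\|_r\le Cs^{\frac1r-1},\qquad\|\nabla S\|_2\le Cs^{-1}.\tag{32}$$

We estimate the four terms of $g^0$ in the norm of (30).

The first satisfies (30) by (17) and (31).

For the second, use (17) on $\ker L$ and (24). They give the bound $Ct^{-(1+j)/2}$.

For the third, split the integral at $t/2$. When $s\le t/2$, put the factor $[\xi]^j$ on $\hat{\mathcal R}$. When $s\ge t/2$, put it on $\hat S$. By (18) and (32), the result is at most $Ct^{-(1+j)/2}\log t$.

In the fourth term, the range $s\le1$ contributes at most $Ct^{-(1+j)/2}$. On $[1,t]$ we use the oscillation. Since $|z_\pm|\ge|\xi|$, the operators $z_\pm^{-1}P_\pm(iv\cdot\xi)L^{-1}$ are uniformly bounded. It therefore suffices to estimate
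$$\int_1^tz_\pm e^{(t-s)z_\pm}\hat S(s)\,ds=-\hat S(t)+e^{(t-1)z_\pm}\hat S(1)+\int_1^te^{(t-s)z_\pm}\partial_s\hat S\,ds.$$
By (31) and (32), its norm is at most
$$Ct^{-\frac{1+j}2}+Ct^{-\beta-\frac j2}\Big(1+\int_1^{t/2}s^{\frac1p-2}\,ds\Big)+C\int_{t/2}^t(t-s)^{-\frac j2}s^{-\frac32}\,ds\le Ct^{-\beta-\frac j2}.$$
This proves (30).

**Step 3: conclusion.** Split the low frequencies in (13) at $|\xi|=t^{-1/2}$ and use Cauchy–Schwarz. This gives
$$|g^0|_\infty\le Ct^{-1/2}\|\hat g^0\|_{L^2}+C\sqrt{\log t}\,\big\|[\xi]\hat g^0\big\|_{L^2}\le Ct^{-\beta-\frac12}\sqrt{\log t}.$$
For $t\ge2$, the function $g^0$ solves the equation of Lemma 7 with source $S-(\partial_t+v\cdot\nabla)\bar f$. By Lemma 9, this source is $O(t^{1/q-1})$ in $\|\cdot\|_q$ for $q=2,\infty$.

Fix $b'\in(b,\beta)$ and apply (16) starting from time $2$. We get
$$\|g^0(t)\|_2+\sqrt t\,\|g^0(t)\|_\infty\le Ct^{-b'},\qquad t\ge2.$$
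Times $t\ge T$ therefore contribute at most $CT^{b-b'}$ to $\|g^0\|_X$. Choose $T$ large and then use (29). ∎

### 5.3 Proof of (i)

By (27) and Propositions 11 and 12, the map
$$g\mapsto(I-\mathcal T)^{-1}\big(g^0+\mathcal D\Gamma(g,g)\big)$$
is a contraction on a small ball of $X$. Its fixed point solves (25) and has norm $o(1)$. Choose $m$ so that this norm is at most $\eta$. Interpolating between $q=2$ and $q=\infty$, and undoing the scaling, gives (5).

Now let $f_1,f_2$ be solutions bounded by a small constant $c_0$ in $\|\cdot\|_\infty$. Applying (14) and (15) on successive unit intervals gives
$$\sup_{t\le T}\|f_1-f_2\|_\infty\le C_T\|f_1(0)-f_2(0)\|_\infty.\tag{33}$$
Our solution lies in this class when $m$ is small. This proves uniqueness.

### 5.4 Proof of (ii)

Since $a<1/2$, we may take $b<1/4$. Let $A=U(t)h_{\rm in}$. The moment conditions say that $E(t)h_{\rm in}=0$. By (17), (19), (20) and Lemma 7,
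$$\|A(t)\|_2\le C,\qquad\|A(t)\|_\infty\le C\langle t\rangle^{-3/4},\qquad\sup_{t\le T}\|A\|_\infty\le C_Tm.$$
Because $b+\frac12<\frac34$, interpolation gives, for a large finite $q$,
$$\|A(t)\|_q+\|A(t)\|_\infty\le o(1)\,\langle t\rangle^{-b-1/2}.$$

Seek $f=\bar f+A+g$. Equation (25) acquires the terms $\mathcal D\Gamma(2\bar f+A,A)$ and $2\mathcal D\Gamma(A,g)$. The function $2\bar f+A$ is bounded in $\|\cdot\|_r$ for every $r>2$, uniformly in time. By (14) and (26), the first new term is $o(1)$ in $X$, and the second has norm at most $o(1)\|g\|_X$. The contraction argument is unchanged, and $\|A+g\|_\infty\le o(1)\langle t\rangle^{-(1+a)/2}$.

### 5.5 Proof of (iii)

Take $u_0=e^{K^2\Delta}\mathrm{BS}[\delta_0]$ with $K$ large, and $\theta_0=0$. Let $f_1$ have datum $u_0\cdot v\sqrt\mu$, and let $f_2$ correspond to $F_{\rm in}=\mu(v-u_0)$. Both data satisfy (3) with a fixed $M$, and (4) with $m=O(1/K)$.

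Suppose both solutions satisfy (5) with $a=1$. Then $h=f_2-f_1$ obeys
$$\|h\|_2\le C\langle t\rangle^{-1/2},\qquad h=U(t)h(0)+\mathcal DS,\qquad S=\Gamma(f_1+f_2,h).$$
By (14) and (22), $\|\nu^{-1}S\|_{3/2}+\|\nu^{-1}S\|_2\le C\langle t\rangle^{-5/6}$. From (17) and Hausdorff–Young,
$$|(U-Z)(t)\phi|_2\le C\langle t\rangle^{-2/3}\big(\|\nu^{-1}\phi\|_{3/2}+\|\nu^{-1}\phi\|_2\big).$$
Apply this to $S$ and to $h(0)$. It follows that $|Z(t)h(0)|_2\le Ct^{-1/2}$.

On the other hand, $\int h(0)e_\theta\,dv=\frac12|u_0|^2$. The projections $P_j$ are mutually orthogonal, so for large $t$,
$$|Z(t)h(0)|_2\ge c\big\|e^{\kappa_\theta t\Delta}|u_0|^2\big\|_2\ge\frac c{\sqrt t}\int_{|x|\le\sqrt t}|u_0|^2\,dx\ge\frac{c\log t}{\sqrt t}.$$
This is a contradiction. The obstruction is the logarithmically divergent kinetic energy of the vortex. Theorem 1 is proved. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Let $u^\ell$ be the Navier–Stokes solution with initial vorticity $e^{\ell^2\Delta}\omega_0$. The maximum principle for the vorticity gives $\|u^\ell(t)\|_\infty\le CM/\ell$. So Theorem 1 applies when $\ell\ge K_0\varepsilon$, and it remains to compare $u^\ell$ with $u$.

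The derivative $w=\partial_\ell u^\ell$ solves the equation linearized at $u^\ell$, with datum $2\ell\nabla^\perp e^{\ell^2\Delta}\omega_0$. Choose $p\in(1,2)$ and $\delta>0$ with $a=2/p-1-2\delta$. Gronwall's lemma gives $\|w(t)\|_p\le C\ell^{2/p-2}$ for $t\le\ell^2$.

For $t\ge\ell^2$, use Theorem 5. Then use the smoothing bound $\|\Phi_{u^\ell}(t,t/2)\|_{L^p\to L^q}\le Ct^{1/q-1/p}$, which follows from (6) and (8). We get
$$\|\partial_\ell u^\ell(t)\|_q\le Ct^{\frac1q-\frac1p}(t/\ell^2)^\delta\,\ell^{\frac2p-2}=C\ell^{a-1}t^{\frac1q-\frac{1+a}2}.$$
Integrate in $\ell$. Lemma 6 identifies the limit at $\ell=0$ with $u$. ∎

**Corollary 3.** The circulation of $u_{\rm in}^\varepsilon$ around the circle of radius $r$ is $\chi(\varepsilon^\gamma r)\,r^2/(r^2+K^2\varepsilon^2)$. Its total variation in $r$ equals $\|\operatorname{curl}u_{\rm in}^\varepsilon\|_1$, and is bounded independently of $K$ and $\varepsilon$. Also $\varepsilon\|u_{\rm in}^\varepsilon\|_\infty\le C/K$. So Theorem 1 applies for large $K$. By radial symmetry, the fluid solution is $e^{\kappa_ut\Delta}u_{\rm in}^\varepsilon$.

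The difference $u_{\rm in}^\varepsilon-\mathrm{BS}[\delta_0]$ is the sum of a field with $L^1$ norm $CK\varepsilon$ and a field bounded by $C\varepsilon^\gamma$. Hence
$$\|e^{\kappa_ut\Delta}u_{\rm in}^\varepsilon-V^1(t)\|_\infty\le CK\varepsilon/t+C\varepsilon^\gamma.$$
This proves the first assertion.

Let $f_*$ be the solution with $\varepsilon=1$ and datum $\frac{y^\perp\cdot v}{2\pi(|y|^2+K^2)}\sqrt\mu$. The same argument gives its existence and asymptotics. The rescaled datum (DG) differs from $f_*(0)$ by $O(\varepsilon^{1+\gamma})$ in $\|\cdot\|_\infty$, so (33) gives convergence on bounded intervals of $\tau$. Both solutions are $O(\tau^{-1/2})$ uniformly in $\varepsilon$, so the convergence is uniform on $[0,\infty)$. ∎

**Corollary 4.** The long-time result of [GG] recalled in Section 2, with $q=1$ and $q=\infty$, gives $\sqrt t\,\|u-V^\alpha\|_\infty\to0$. By Nash's estimates, the propagator for $\theta$ has norm $O(t^{-1})$ from $L^1$ to $L^\infty$, and $O(t^{-1/2})$ from $L^2$ to $L^\infty$. Since $L^1\cap L^2$ is dense in $L^2$, we get $\sqrt t\,\|\theta\|_\infty\to0$. Now apply (5) with $q=\infty$. ∎
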